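\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,stmaryrd}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Nm}{\mathrm{N}}
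\newcommand{\ori}{\mathrm{or}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\ind}{ind}

\title[The ETNC without Schneider's conjecture]{On the equivariant Tamagawa number conjecture for totally real fields without Schneider's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix an odd prime $p$, an odd integer $r>1$ and a Galois extension $E/K$ of totally real number fields with group $G$. Nickel deduced the $p$-part of the equivariant Tamagawa number conjecture for $(h^0(\Spec(E))(r),\Z[G])$ from the equivariant Iwasawa main conjecture, the $p$-adic Beilinson conjecture and Schneider's conjecture. We remove the last two hypotheses for permutation characters and absolutely abelian characters. In particular, the Tamagawa number conjecture for this pair holds unconditionally at every odd prime if $G\simeq S_n$ with $n\le 8$, or if $K=\Q$ and $G$ is the affine group of a finite field.
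\end{abstract}

\maketitle

\section{Introduction}

Consider a Galois extension $E/K$ of totally real number fields with group $G$, and an odd integer $r>1$. Burns and Flach \cite{BF1} attach to the pair $(h^0(\Spec(E))(r),\Z[G])$ an element $T\Omega(E/K,r)$ of $K_0(\Z[G],\R)$. It compares the values of Artin $L$-functions at $s=r$ with the regulator on $K_{2r-1}(E)$ and with \'etale cohomology. The equivariant Tamagawa number conjecture (ETNC) predicts that it is zero.

For $E$ abelian over $\Q$ this is a theorem of Burns and Flach \cite{BF2}, who build on work of Burns and Greither. Now let $E$ be arbitrary and let $p$ be an odd prime. Following a strategy for $r=1$ due to Burns and Venjakob \cite{BV} and to Johnston and Nickel \cite{JN1}, Nickel \cite[Theorem 4.19]{Ni} derived the $p$-part of the ETNC from three conjectures. The first is the equivariant Iwasawa main conjecture (EIMC), which is known in many cases \cite{RW,Ka,JN2}. The second is the $p$-adic Beilinson conjecture \cite{BBJR}, which Coleman \cite{Cm} proved for absolutely abelian characters. The third is Schneider's conjecture that the $p$-adic regulator does not vanish, which is open even for $\Q$. A related non-equivariant implication is due to Burns and Sano \cite{BS}. The recent results of Atsuta \cite{At} at positive integers concern critical values, where no regulator occurs.

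We show that the second and third conjectures are needed only for a set of characters that generates the character group of $G$ modulo permutation characters and absolutely abelian characters (Theorem \ref{thm:main}). This set may be empty. For instance, the $p$-part of the ETNC holds unconditionally for all odd $r>1$ and all totally real $S_n$-extensions with $n<p^2$, over any base field. It also holds for all odd $r>1$, all odd $p$ and all totally real extensions of $\Q$ with group $\Aff(q)$, which settles the leading example of \cite{Ni} for odd $r$. In these statements $p$ may ramify and may divide $|G|$.

The main step is an exact identity. The main conjecture provides a way of taking determinants which sends the $p$-adic regulator map to the $p$-adic $L$-value. Theorem \ref{thm:trivial} says that, for every totally real field $F$, it sends Beilinson's regulator map to the truncated value $\zeta_{F,S}(r)$. This contains the $p$-adic Beilinson conjecture and the $p$-part of the Bloch--Kato conjecture for $\zeta_F(r)$. It is stronger than the two together, because the former reads $0=0$ if Schneider's conjecture fails, and the latter holds only up to a unit. The exact identity is what allows us to control the torsion in $K_0(\Z_p[G],\Q_p)$.

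As in Borel's work \cite{Bo2}, we obtain an element of $\bigwedge^{[F:\Q]}K_{2r-1}(F)\otimes\Q$ from the fundamental class of a locally symmetric space (\S\ref{sec:homology}). We express its $p$-adic regulator as a boundary term of an Eisenstein class (\S\ref{sec:eis}). The class is a version of those of Sczech \cite{Sc}, Nori \cite{No} and Beilinson, Kings and Levin \cite{BKL}, and the result is a higher analogue of Colmez's residue formula \cite{Cz}. The comparison with Chern classes in \S\ref{sec:chern} adapts work of Huber and Kings \cite{HK}. If the regulator vanishes, we differentiate the formula modulo $p^m$ at auxiliary primes, chosen as in the methods of Kolyvagin and of Taylor and Wiles. In rank one the derivatives are those of Dasgupta and Spie{\ss} \cite{DS}. In higher rank they are modelled on Venkatesh's derived Hecke operators \cite{Ve}.

We do not prove the full conjecture. For general characters even its rationality part, a higher analogue of Stark's conjecture, remains open. Nor do we treat $p=2$, or the minus parts for even $r$ that are also considered in \cite{Ni}.

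\subsection*{Notation and conventions}
Throughout, $p$ is an odd prime and $r>1$ is odd. We regard complex numbers as $p$-adic numbers through an isomorphism $j:\C\simeq\C_p$. The Teichm\"uller character is $\omega$, the absolute norm is $\Nm$, and $E_\infty$ is the cyclotomic $\Z_p$-extension of $E$. A character of $\Gal(E/K)$ is \emph{absolutely abelian} if it factors through an extension of $K$ that is abelian over $\Q$.

\section{A refinement of the $p$-adic Beilinson conjecture}

\subsection{Determinants}
We call a complex over a commutative ring $B$ \emph{square} if it is isomorphic in the derived category to a complex $d:C^1\to C^2$ of free modules of equal finite rank in degrees $1$ and $2$. A \emph{trivialisation} is an isomorphism $\Det:\det(C^2)\otimes\det(C^1)^{-1}\simeq B$. It assigns an element $\Det(\psi)\in B$ to every map $\psi:C^1\to C^2$. Trivialisations can be transported along quasi-isomorphisms and base changes, and multiplied along mapping fibres. The element $\Det(d)$ is compatible with these operations.

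\subsection{The main conjecture}
Let $E/K$ and $G$ be as in the introduction. Let $S$ be a finite set of places containing the archimedean, $p$-adic and ramified ones. Chern classes and the Bloch--Kato exponential give isomorphisms
\begin{align*}
H_E&:=H^1(\cO_{E,S},\Q_p(r))\simeq K_{2r-1}(E)\otimes\Q_p,\\
P_E&:=\textstyle\bigoplus_{w\mid p}H^1(E_w,\Q_p(r))\simeq E\otimes\Q_p .
\end{align*}
All other global and local cohomology groups of $\Q_p(r)$ vanish (see \cite[\S3]{Ni}). So if $\mu_p$ is the localisation map, then
\begin{equation}\label{eq:model}
R\Gamma_c(\cO_{E,S},\Q_p(r))\simeq[H_E\xrightarrow{\mu_p}P_E].
\end{equation}
Beilinson's regulator is an isomorphism $\mu_\infty:H_E\otimes\C_p\simeq P_E\otimes\C_p$.

Put $\mathcal G=\Gal(E_\infty/K)$ and $C_\infty=R\Gamma_c(\cO_{K,S},\Z_p\llbracket\mathcal G\rrbracket^\sharp(r))$. For a character $\chi$ of $G$, the $\chi$-twist $C_{\infty,\chi}$ is a perfect complex over $\cO_\chi\llbracket T\rrbracket$ with torsion cohomology. Let $f_\chi$ be the quotient of power series which describes $L_{p,S}(s,\chi\omega^{1-r})$, with $T=0$ corresponding to $s=r$. By the EIMC for $E/K$ we mean \cite[Conjecture 4.4]{Ni} for $E(\zeta_p)^+_\infty/K$. We use the following results in the form given in \cite[\S4.2, \S4.4]{Ni}.

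\begin{theorem}[\cite{Wi,RW,Ka,JN2}]\label{thm:MC}
Each $f_\chi$ is a characteristic element of $C_{\infty,\chi}$. The complex $C_\infty$ has a characteristic element in $K_1$ of the total quotient ring of $\Z_p\llbracket\mathcal G\rrbracket$. Under the EIMC it has one whose $\chi$-twists are the $f_\chi$. The EIMC holds if $G$ has abelian Sylow $p$-subgroups, or if the $\mu$-invariant of $E(\zeta_p)$ vanishes.
\end{theorem}

The localisation of $C_{\infty,\chi}$ at the ideal $(T)$ is square, since modulo $T$ it is the $\chi$-part of \eqref{eq:model}. It has a unique trivialisation sending the differential to $f_\chi$. Let $\Det_\chi$ be the reduction of this trivialisation modulo $T$. Then
\begin{equation}\label{eq:Lp}
\Det_\chi(\mu_p)=L_{p,S}(r,\chi\omega^{1-r}).
\end{equation}

\subsection{The refined formula}

\begin{definition}
Put $\varepsilon(\chi)=L_S(r,\chi)/\Det_\chi(\mu_\infty)\in\C_p^\times$. We say that the \emph{refined formula} holds for $\chi$ if $\varepsilon(\chi)=1$ for every choice of $j$.
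\end{definition}

Enlarging $S$ multiplies numerator and denominator by the same Euler factors. Moreover, $\varepsilon$ turns sums into products and, by Shapiro's lemma, is invariant under induction and inflation. The $p$-adic Beilinson conjecture for $\chi\omega^{1-r}$ states that
\[
L_{p,S}(r,\chi\omega^{1-r})=\det(\mu_p\mu_\infty^{-1})^\chi\cdot L_S(r,\chi).
\]
By \eqref{eq:Lp} it follows from the refined formula. The two are equivalent if the $\chi$-part of $\mu_p$ is injective, that is, if the $\chi$-part of Schneider's conjecture holds.

\begin{prop}\label{prop:descent}
Assume the refined formula for all characters of $G$. Then $T\Omega(E/K,r)$ lies in $K_0(\Z[G],\Q)$ and its $p$-part is torsion. Under the EIMC its $p$-part vanishes.
\end{prop}

\begin{proof}
Choose a $\Q[G]$-isomorphism $\phi:K_{2r-1}(E)\otimes\Q\simeq E$. The element $(L_S(r,\chi)/\det(\mu_\infty\phi^{-1})^\chi)_\chi$ of the centre of $\C[G]$ is sent to $(\Det_\chi(\phi))_\chi$ by every $j$. It is therefore rational, and this is the first assertion.

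By its definition \cite[\S3.4, \S4.3]{BF1}, the image of $\pm T\Omega(E/K,r)$ in $K_0(\Z_p[G],\C_p)$ is the class of $R\Gamma_c(\cO_{E,S},\Z_p(r))$ together with the trivialisation of \eqref{eq:model} whose $\chi$-part sends $\mu_\infty$ to $L_S(r,\chi)$. A characteristic element of $C_\infty$ trivialises its determinant over $\Z_p\llbracket\mathcal G\rrbracket$. By base change it trivialises that of $R\Gamma_c(\cO_{E,S},\Z_p(r))$ over $\Z_p[G]$. By Theorem \ref{thm:MC}, the $\chi$-parts of this trivialisation differ from the $\Det_\chi$ by a unit $(u_\chi)$ of the maximal order in the centre of $\Q_p[G]$. Under the EIMC we may take $u_\chi=1$. So the above image is
\begin{equation}\label{eq:TOmega}
\partial\bigl((\varepsilon(\chi)u_\chi)_\chi\bigr),
\end{equation}
where $\partial$ is the boundary map of relative $K$-theory. Finally, some power of $(u_\chi)$ is a reduced norm from $\Z_p[G]^\times$.
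\end{proof}

\begin{lemma}\label{lem:abelian}
The refined formula holds for absolutely abelian characters.
\end{lemma}

\begin{proof}
We may assume that $K=\Q$ and that $G$ is abelian. The ETNC holds for every layer of $E_\infty/\Q$ by \cite{BF2}. So by \eqref{eq:TOmega} the numbers $\varepsilon(\chi)$, for the finite order characters $\chi$ of $\mathcal G$, are the values of one element of $\Z_p\llbracket\mathcal G\rrbracket$. For all but finitely many $\chi$ the value \eqref{eq:Lp} is non-zero, and then $\varepsilon(\chi)=1$ by Coleman's theorem (see \cite[Proposition 4.17]{BBJR}). Hence that element is $1$.
\end{proof}

\section{Homology of general linear groups}\label{sec:homology}

\subsection{Setup and auxiliary primes}
Until the proof of Theorem \ref{thm:trivial}, let $F$ be a totally real field of degree $g\ge3r$, with ring of integers $\cO$ and discriminant $d_F$. Order its embeddings $\sigma$, and choose an integral basis $b_1,\dots,b_g$ with $\det(\sigma b_i)=\sqrt{d_F}$. A constant is \emph{universal} if it depends only on $p$, $r$, $g$ and $j$. We write $\doteq$ for equality up to a non-zero universal constant.

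Let $H=H_F$ and $P=P_F$. Let $\Det$ be the trivialisation for the trivial character, with $S$ the set of places above $p$ and $\infty$. Put
\[
\delta=\dim\ker(\mu_p)=\dim\coker(\mu_p).
\]
Fix a prime $\fl=(\pi)$ not above $p$, with $\pi$ totally positive, and put $\ell=\Nm\fl$.

Our objects will depend on an integer $m\ge1$, and $A$ denotes $\Z/p^m$. \emph{To all homology, cohomology and Ext groups we tacitly apply the exact functor $(M_m)_m\mapsto\Q\otimes\prod_mM_m$.} Thus a group vanishes if it is killed by a non-zero integer independent of $m$. The ring $A$ becomes a non-zero $\Q_p$-algebra $\bA$.

Let $q$ be a prime with $\Nm q\equiv1\bmod p^m$. Trivialising $A(1)$ over $F_q$ identifies $H^1(F_q,A(r))$ with $\Hom(F_q^\times,A)$. If $\lambda_q$ is a character mapping $\cO_q^\times$ onto $A$, this group has the basis $\ord_q,\lambda_q$. Let $f_q,\partial_q$ be the dual basis.

\begin{lemma}\label{lem:primes}
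For each $m$ one can choose a set $Q$ of $\delta$ primes $q\nmid p\fl$ such that the following hold.
\begin{enumerate}
\item We have $\Nm q\equiv1\bmod p^m$. There is a character $\lambda_q:G_F\to A$, unramified outside $q$ and trivial at $\fl$, which maps the inertia group at $q$ onto $A$.
\item The $f_q$ induce an isomorphism $\ker(\mu_p)\otimes\bA\simeq\bA^Q$.
\item The group $H_Q=H^1(\cO[1/p\fl Q],A(r))$ is $(H\otimes\bA)\oplus\bigoplus_q\bA x_q$, with the $x_q$ dual to the $\partial_q$. The $\mu_p(x_q)$ form a basis of $\coker(\mu_p)\otimes\bA$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Poitou--Tate duality, $H'=H^1(\cO[1/p],\Q_p(1-r))$ is dual to $\coker(\mu_p)$. Let $\Sigma\ni\fl$ be a finite set of primes generating the class group. Restriction of cocycles and Kummer theory give a homomorphism from $G_{F(\mu_{p^\infty})}$ to
\[
\Hom(\ker(\mu_p),\Q_p(r))\oplus\Hom(H',\Q_p(1-r))\oplus\Hom(\cO_\Sigma^\times,\Q_p(1)).
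\]
Its projections span the first two summands, by inflation-restriction. Its image is Galois stable and the three weights are distinct. So the image contains a full lattice in the sum of the first two summands.

Choose $\delta$ elements that give bases of both summands and vanish in the third. By Chebotarev's theorem choose primes $q$, split in $F(\mu_{p^m})$, whose Frobenius elements agree with them modulo $p^m$. Then (ii) holds. The $\Sigma$-units are $p^m$-th powers modulo $q$, so class field theory gives (i). The decomposition in (iii) follows from the localisation sequence, since $H^2(\cO[1/p\fl],\Q_p(r))=0$. By global reciprocity, $\mu_p(x_q)$ pairs with $y\in H'$ to a unit times $y(\mathrm{Frob}_q)$. This gives the last claim.
\end{proof}

By (ii) and (iii), the following map is an isomorphism:
\begin{equation}\label{eq:psi}
\psi=\mu_p+\sum_{q\in Q}\mu_p(x_q)f_q:\ H\otimes\bA\longrightarrow P\otimes\bA .
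\end{equation}

\subsection{Complexes of lattices}
Let $q\in Q$ and let $V$ be an $F_q$-vector space of dimension $n$. We work in the derived category of smooth $A$-representations of $\GL(V)$. Let $\cS(V)$ be the module of locally constant functions with compact support. Since $\Nm q=1$ in $A$, it has an invariant integral for which all lattices have volume $1$.

Let $\cP^0$ be free on the lattices $\Lambda\subset V$, and let $\cP^1$ be free on the pairs $\Lambda\supset\Lambda'$ of index $\Nm q$. Define $\cP(V)=[\cP^0\to\cP^1]$, in cohomological degrees $0$ and $1$, by
\[
\Lambda\longmapsto\sum_{\Lambda'}(\Lambda\supset\Lambda')-\sum_{\Lambda''}(\Lambda''\supset\Lambda).
\]
Write $G_\Lambda$ and $G_{\Lambda,\Lambda'}$ for stabilisers. There is an exact sequence
\begin{equation}\label{eq:symbol}
H^i(G_\Lambda,N)\to\Ext^i(\cP(V),N)\to H^{i+1}(G_{\Lambda,\Lambda'},N)\to H^{i+1}(G_\Lambda,N).
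\end{equation}
The last map is the difference of the corestrictions to the conjugate groups $G_\Lambda$ and $G_{\Lambda'}$. We write the first map as $x\mapsto[x]$ and call the second the \emph{symbol}. Put $\xi_0=[1]:\cP(V)\to A$.

If $n=1$, then $\cP(V)\simeq A[-1]$ and $\Hom(\cP(V),N)=H^1(F_q^\times,N)$. We normalise signs so that $[x]$ sends a uniformiser to $x$ and the symbol is restriction to $\cO_q^\times$. As in \cite{DS}, a homomorphism $\alpha:F_q^\times\to A$ gives a class
\[
c_\alpha\in H^1(F_q^\times,\cS(F_q)),\qquad c_\alpha(a)=(1-a)(\alpha\cdot1_{\cO_q}).
\]
It is linear in $\alpha$ and has symbol $a\mapsto\alpha(a)1_{\cO_q}$. Moreover $c_{\ord}=[1_{\cO_q}]$.

Let $U$ be the unipotent radical of the stabiliser of a flag with graded pieces $V_i$. The functor of $U$-coinvariants is exact. The complex $\cP(V)_U$ is the quotient of $\bigotimes_i\cP(V_i)$ by its terms of degree $>1$. Indeed, the $U$-orbit of a lattice or of a pair is determined by its graded pieces, and the multiplicities in the differential are powers of $\Nm q$. The symbols of a morphism $\xi_U$ are obtained by restricting those of $\xi$ to the Levi subgroup, at pairs that split along the flag.

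\begin{lemma}\label{lem:xi}
Let $n\ge2$, and let $\alpha:G_{\Lambda,\Lambda'}\to A$ be $\lambda_q$ of the action on $\Lambda/\Lambda'$. There is a morphism $\xi:\cP(V)\to\cS(V)$ with symbol $\alpha\cdot1_\Lambda$. If $n=r$ and $W\subset V$ is a line, the composite
\[
\cP(W)\otimes\cP(V/W)\to\cP(V)_U\xrightarrow{\xi_U}\cS(V)_U\xrightarrow{\mathrm{res}}\cS(W)
\]
equals $c_{\lambda_q}\otimes\xi_0+c_{\ord}\otimes\xi'$ for some $\xi':\cP(V/W)\to A$.
\end{lemma}

\begin{proof}
Identify $\Lambda/\Lambda'$ with the residue field. Then $\alpha\cdot(1_\Lambda-1_{\Lambda'})$ is, up to sign, the coboundary of the function $\lambda_q(v\bmod\Lambda')$ on $\Lambda\setminus\Lambda'$. Both corestrictions of $\alpha$ equal $\lambda_q\circ\det$, as one checks on $\mathrm{diag}(a,1,\dots,1)$ with $a$ a root of unity. So $\alpha\cdot1_\Lambda$ is killed by the last map in \eqref{eq:symbol}, and $\xi$ exists.

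First take for $\xi'$ the integral of the corresponding morphism for $V/W$. Then both sides are defined on $\cP(V)_U$ and have the same symbols. So they differ by $[x]$ for some $x\in\cS(W)^{\cO_q^\times}$. This is a multiple of $c_{\ord}\otimes\xi_0$, which we absorb into $\xi'$.
\end{proof}

We write $\bar\xi:\cP(V)\to A$ for the integral of $\xi$.

\subsection{A vanishing lemma}
Put $R=\cO[1/\fl Q]$, and let $\cV_n$ be the groupoid of projective $R$-modules $V$ of rank $n\le r$. Its homology is the sum of the homology of the groups $\GL(V)$ over the isomorphism classes. Put $V_p=V\otimes\Z_p$ and $V_\R=V\otimes\R$. Write $V_q$, $V_\fl$ and $V_Q=\prod_qV_q$ for the completions. We use the following coefficient systems:
\begin{itemize}
\item $\cP=\bigotimes_{q\in Q}\cP(V_q)$, with the tensor products $\xi$, $\bar\xi$, $\xi_0$ of the morphisms above;
\item $\nu=\Nm\circ\det$ and $\ori=\mathrm{sgn}\circ\Nm\circ\det$;
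\item $\mathsf L$, the free $A$-module on the lattices in $V_\fl$;
\item $\cM$, the locally constant compactly supported measures on $V_\fl$, and its submodule $\cM^0$ of measures of mass zero;
\item $\sT$, the augmented chain complex of the Tits building, with flags of $k$ non-zero proper subspaces in homological degree $k$.
\end{itemize}
The basis $(b_i)$ identifies $\nu$ with $\det_{\Z_p}V_p$, and $\ori$ with the orientations of $V_\R$. Oriented bases of $\cO$-lattices then identify $\nu\otimes\ori$ with the line of Haar measures on $V_\fl$. We map $\mathsf L$ to $\cM$ by sending $\Lambda$ to its Haar probability measure $h_\Lambda$.

For a summand $W\subset V$, put $\cM^W=\ker(\cM(V)\to\cM(V/W))$. Restriction of densities to $W$ identifies the coinvariants of $\cM^W$ under $\Hom(V/W,W)$ with $\cM^0(W)\otimes(\nu\otimes\ori)(V/W)$. Indeed, an element of $\cM^W$ vanishing on $W_\fl$ is killed by averaging over a large compact group of such shears.

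\begin{lemma}\label{lem:vanish}
Let $\cV$ be the groupoid of modules $V\in\cV_n$ with a flag whose graded pieces have ranks $n_1,\dots,n_s$, where $s\ge2$. Let $W$ be the first step of the flag. Then
\[
H_k(\cV,\cP\otimes N)=0\quad\text{for}\quad k>gn(n+1)/2+n-g
\]
if $N$ is $A$, $\ori$ or $\cM(V/W)$. The same holds for $N=\cM$ unless the type is $(1,n-1)$.
\end{lemma}

\begin{proof}
For the last claim it suffices to treat $N=\cM^W$. We may replace $\cP$ by one of its terms. Write the stabiliser of the flag as $U\rtimes M$, and let $u=\dim_\Q(U\otimes\Q)$. We use the Hochschild--Serre spectral sequence.

The group $U$ is a union of finitely generated nilpotent groups, which act on the coefficients locally through finite quotients of order prime to $p$. Hence $H_i(U,\cP\otimes N)=H_i(U,A)\otimes\cP_U\otimes N_U$. The terms of $\cP_U$ are induced from $\fl$-arithmetic subgroups of $M$. These act properly on a product of symmetric spaces and buildings of dimension $gn(n+1)/2-u+n$. Their subgroups of level $p$ are torsion-free and have bounded index. So the homology of $M$ vanishes above this dimension.

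It remains to show that the rows $i>u-g$ vanish. The group $H_i(U,A)$ is filtered by subquotients of $\bigwedge^i(\mathrm{gr}\,U\otimes A)$, and central elements of $M$ act trivially on the homology of $M$. So it suffices to find a central element, independent of $m$, that has no eigenvalue $1$ on $\bigwedge^i\mathrm{gr}\,U\otimes\cP_U\otimes N_U$.

In the first three cases take $(\pi,1,\dots,1)$. It acts trivially on $\cP_U\otimes N_U$. At least $g$ of its eigenvalues on $\mathrm{gr}\,U$ are conjugates of $\pi$, and the others are $1$. So it has the required property.

For $N=\cM^W$ take $(1,\dots,1,\pi^{-1})$, which acts on $\cP_U\otimes N_U$ by $\ell^{-n_s}$. Exactly $gn_s(n-n_s)$ of its eigenvalues on $\mathrm{gr}\,U$ are conjugates of $\pi$, and the others are $1$. Taking norms, a product of $a$ conjugates of $\pi$ can equal $\ell^{n_s}$ only if $a=gn_s$. Then $i\le u-gn_s(n-n_s-1)$, which is at most $u-g$ unless $n_s=n-1$.
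\end{proof}

\subsection{Fundamental classes}
Let $Y_n$ be the orbifold of projective $\cO$-modules of rank $n$ with a Euclidean metric at each real place, up to a common scalar. It has dimension $D_n=gn(n+1)/2-1$ and orientation system $\ori^{n+1}$. By \cite{BoS}, the homology of $\cV_n$ with coefficients in $\sT\otimes\cP^0\otimes\mathsf L\otimes\ori^{n+1}$ is the Borel--Moore homology of $Y_n$ with coefficients in its orientation system.

The other terms of $\cP$ give finite covers of $Y_n$, so none of them has homology above degree $D_n$. The differential is a difference of transfer maps, and hence kills the fundamental class. There is therefore a unique class
\[
\vartheta_n\in H_{D_n}(\cV_n,\sT\otimes\cP\otimes\mathsf L\otimes\ori^{n+1})
\]
whose $\cP^0$-component is $[Y_n]$. Since $g\ge3r$, Lemma \ref{lem:vanish} shows that its image under $\mathsf L\to A$ comes from a unique class
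\[
Z_n\in H_{D_n}(\cV_n,\cP\otimes\ori^{n+1}).
\]
The same construction without $Q$ and with rational coefficients gives a class $Z_n^0$ over $\cO[1/\fl]$. By uniqueness its image is $\xi_{0*}Z_n$.

\subsection{The complex regulator}
For each odd $i$ with $3\le i\le r-2$, choose $g$ classes in $H^{2i-1}(\GL(F),\Z)$ that are rationally primitive and form a basis of $\Hom(K_{2i-1}(F),\Q)$. They exist because $K_{2i-1}(F)$ is finitely generated and the $k$-invariants of an infinite loop space have finite order \cite{Ar}. Also choose $g-1$ homomorphisms $F^\times\to\Z$ that are independent on $\cO^\times$, and compose them with the determinant. Let $\gamma$ be the product of all these classes. It has degree $D_{r-2}$.

Let $e$ be the Euler class of $V_\R$, and put $\kappa=\langle e\cup\gamma,Z^0_{r-1}\rangle\in\Q$. Define $z\in\bigwedge^gK_{2r-1}(F)\otimes\Q$ by
\[
(y_1\wedge\dots\wedge y_g)(z)=\langle y_1\cup\dots\cup y_g\cup\gamma,Z_r^0\rangle
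\]
for primitive classes $y_i$ of degree $2r-1$. For a linear map $\phi:H\to P$, possibly after extension of scalars, write $(\bigwedge^g\phi)(z)=\det_z(\phi)\,b_1\wedge\dots\wedge b_g$.

\begin{prop}\label{prop:volume}
We have $\kappa\ne0$ and $\det_z(\mu_\infty)\doteq d_F^{\,r-1}\zeta_F(r)\kappa$.
\end{prop}

\begin{proof}
Consider a continuous class of $\GL_n(F\otimes\R)$ of degree $D_n$ with values in $\ori^{n+1}$. It is given by an invariant form $\theta$ on the cone of metrics. We claim that $\langle\theta,Z_n^0\rangle=\int_{Y_n}\theta$.

By van Est's theorem, the forms invariant under a proper real parabolic subgroup compute its continuous cohomology. This equals the cohomology of the Levi quotient, and so vanishes above degree $D_n+1-g$ for the stabiliser of an $F$-rational flag. Thus $\theta$ extends to a cocycle $(\theta_{\mathcal F})$ on $\sT$, with $\theta_{\mathcal F}$ invariant under the real stabiliser of the flag $\mathcal F$. That stabiliser acts transitively, so $\theta_{\mathcal F}$ is bounded. Now $\langle\theta,Z_n^0\rangle$ is the sum of the integrals of the $\theta_{\mathcal F}$ over the faces of any truncation of $Y_n$ as a manifold with corners \cite{Sa}. As the truncations exhaust $Y_n$, the volumes of their proper faces tend to zero. This proves the claim.

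Over $\cO[1/\fl]$ the class $\gamma$ is continuous. It is a product of $g-1$ linear forms in the $\log|\sigma\det|$ and of the Borel classes of degrees $5,9,\dots,2r-5$ at all real places, times a non-zero real number that does not depend on $n$. The Borel classes generate the cohomology of $SU(n)/SO(n)$, together with the Euler class if $n$ is even, and the product of these generators is non-zero \cite{Bo1}. Hence $\kappa\neq0$ and
\[
\sqrt{d_F}\,{\det}_z(\mu_\infty)/\kappa\doteq\mathrm{vol}(Y_r)/\mathrm{vol}(Y_{r-1}).
\]
The result follows from Siegel's formula \cite{We}, which states that
\[
\mathrm{vol}(Y_n)\doteq d_F^{\,n^2/2}\,\mathrm{Res}_{s=1}\zeta_F(s)\prod_{i=2}^n\zeta_F(i).\qedhere
\]
\end{proof}

\section{Eisenstein classes}\label{sec:eis}

\subsection{Construction}
Let $V\in\cV_n$, and let $V_p^\times\subset V_p$ be the set of vectors that are primitive at every place above $p$. Put $\cS=\cS(V_\fl\times V_Q\times V_p)$, and let $\cS^0$ consist of the functions with integral zero along $V_\fl$. A subscript $\times$ indicates support in $V_p^\times$. For a module $N$ with an action of the translation group $V$, put $\cC(N)=C_*(V_\R)\otimes_{\Z[V]}N$, where $C_*$ denotes singular chains. This complex computes $H_*(V,N)$, and contains $N$ as the chains at the origin. There is a $\GL(V)$-equivariant map
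\[
\mathrm{ev}:\cC(\cS)\to C_*(V_\R,V_\R\setminus0;A)\simeq\ori[gn],\qquad s\otimes\phi\mapsto\sum_{v\in V}\phi(v)(v+s).
\]
It kills $\cS_\times$. The complex $\cC(\cS^0)$ is acyclic, because the Fourier expansion of a function in $\cS^0$ along a lattice in $V_\fl$ involves only non-trivial characters of order prime to $p$. We define
\[
\Eis_V:\cS^0_\times[1]\xleftarrow{\ \sim\ }\cC(\cS^0)/\cS^0_\times\xrightarrow{\mathrm{ev}}\ori[gn].
\]
After twisting by Haar measures this is a morphism
\[
\cM^0\otimes\cS(V_Q)\otimes\cS(V_p^\times)\to\nu[gn-1].
\]

The Koszul complex shows that $H^i(V_p,\Z_p\llbracket V_p\rrbracket\otimes\nu)$ vanishes for $i\ne gn$. For $i=gn$, the total mass identifies it with $H^{gn}(V_p,\nu)=\Z_p$. So the generator extends to a unique class
\[
\mathbf e\in H^{gn}_{\mathrm{cts}}(V_p\rtimes\GL(V_p),\Z_p\llbracket V_p\rrbracket\otimes\nu).
\]
We view $\mathbf e$ as a morphism $\cS(V_p)\to\nu[gn]$.

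\begin{lemma}\label{lem:eis}
The following hold up to universal signs.
\begin{enumerate}
\item The composite of $\Eis_V$ with the connecting morphism $A[-1]\to\cM^0$ is integration over $V_Q$ followed by $\mathbf e$.
\item Let $W\subset V$ be a summand. Equivariantly for the stabiliser of $W$, and on functions with integral zero along $W_\fl$, we have $\Eis_V=e(V/W)\cup(\Eis_W\circ\mathrm{res})$.
\item Let $V\subset F$ have rank one. Let $X$ be the set of totally positive elements of norm one in $F\otimes\R$. Let $\phi\in\cS^0_\times$ be $\Z$-valued and invariant under the totally positive units $\cO_+^\times$. Then
\[
\langle\Eis_V(\phi),[X/\cO_+^\times]\rangle=\sum_{v\gg0,\ v\bmod\cO_+^\times}\phi(v)\Nm v^{-s}\Big|_{s=0}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The subcomplex $\cS_\times+\cC(\cS^0)$ of $\cC(\cS)$ is quasi-isomorphic to $\cS_\times/\cS_\times^0$. Its projection to $\cC(\cS^0)/\cS^0_\times$ is the connecting morphism. Integration over $V_\fl\times V_Q$ induces a quasi-isomorphism on $\cC$. Hence the composite in question is integration over $V_Q$ followed by $\cS(V_p)\to\cC(\cS(V_p))\to\nu[gn]$.

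This last morphism is equivariant for $V\rtimes\GL(V)$ in the derived category, since it factors through $C_*(V_\R)\otimes\cS(V_p)$. On constant functions and translations it is the canonical class, because $\mathrm{ev}$ sends a fundamental parallelotope to the orientation. As for $\mathbf e$, these two properties determine it.

(ii) On these functions we may replace $\cC$ by the acyclic complex $C_*(W_\R)\otimes_{\Z[W]}(-)$. Then only $v\in W$ contribute to $\mathrm{ev}$. The inclusion of $(W_\R,W_\R\setminus0)$ in $(V_\R,V_\R\setminus0)$ induces multiplication by the Euler class of the quotient.

(iii) This goes back to Sczech and Nori (see \cite{BKL}), and we recall a proof. The construction works over $\Z_{(p)}$. For a small lattice $\Lambda$, the function $\phi$ defines a cycle in the torus bundle $(X\times V_\R/\Lambda)/\cO_+^\times$. The left-hand side is the intersection number of the zero section with a chain $\Sigma$ bounding this cycle. Here $\Sigma$ is a finite sum of chains $\sum_v\phi_i(v)(v+s_i)$, with $\phi_i$ of mean zero.

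Pull back a compactly supported top form of integral one on $X$ to a form $\beta$ on the positive orthant. Let $h$ be a smooth compactly supported function that equals $1$ near $0$. The form $h(\Nm v/\tau^g)\beta(v/x)$ on $X\times V_\R$, extended by zero, has as differential the current of the zero section plus a smooth form $\rho_\tau$. Periodise and apply Stokes' theorem to $\Sigma$. The boundary term is $\pm\sum\phi(v)h(\Nm v/\tau^g)$. As $\tau\to\infty$ it tends to the right-hand side up to sign, by Mellin inversion, since the Dirichlet series is entire. By Poisson summation the integral of $\rho_\tau$ tends to zero, since the $\phi_i$ have mean zero.
\end{proof}

\subsection{The rank one case}
For $W\in\cV_1$, the function $v\mapsto\Nm v^{-r}$ is an invariant element of $\cS(W_p^\times)\otimes\nu^{-r}$. Let $\vartheta'\in H_{g-1}(\cV_1,\cP\otimes\cM^0\otimes\nu^{r-1})$ be the image of $\vartheta_1$ under
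\[
\Lambda\longmapsto(1-\ell^{1-r})^{-1}(h_\Lambda-h_{\pi\Lambda})\otimes h_\Lambda^{r-1}.
\]
In the last factor $h_\Lambda$ is regarded as a Haar measure on $W_\fl$. For $\alpha_q\in\Hom(F_q^\times,A)$ put
\[
\cE((\alpha_q)_{q\in Q})=\bigl\langle\Eis_W\circ(\mathrm{id}\otimes\textstyle\bigotimes_qc_{\alpha_q}\otimes\Nm^{-r}),\vartheta'\bigr\rangle\in\bA .
\]
This is multilinear. For $Q'\subset Q$, let $\cE_{Q'}$ be its value when $\alpha_q=\lambda_q$ for $q\in Q'$ and $\alpha_q=\ord_q$ otherwise.

Let $B=A[t_q:q\in Q']/(t_q^2)$, with augmentation ideal $I$, and put $\chi=\prod_{q\in Q'}(1+t_q\lambda_q)$. The Deligne--Ribet pseudo-measure \cite{DR} for the modulus $p^\infty Q'$ is given by the partial zeta values at $s=0$. Let $\cL_{Q'}$ be its value at the character $\mathfrak b\mapsto\chi(\mathfrak b)^{-1}\Nm\mathfrak b^{-r}$.

\begin{prop}\label{prop:rankone}
If $\cL_{Q'}=0$ for all $Q'\subsetneq Q$, then $\cE_{Q'}=0$ for all $Q'\subsetneq Q$, and $\cL_Q\doteq\cE_Q\prod_qt_q$.
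\end{prop}

\begin{proof}
We argue as in \cite{DS}. Let $\chi_q$ be the local components of $\chi$. The global character $\chi$ trivialises the coefficient system $\prod_{q\in Q}\chi_q$ on $\cV_1$. So in the definition of $\cE$ we may replace the $c_{\alpha_q}$ by classes in $H^1(F_q^\times,\cS(F_q)\otimes B(\chi_q))$.

Take $[\chi_q1_{\cO_q^\times}]$ for $q\in Q'$ and $[1_{\cO_q}]$ otherwise. These factor through $\cP^0$, so Lemma \ref{lem:eis} (iii) computes the pairing. Let $\mathfrak a$ run through the narrow ideal classes, and $v\gg0$ through $\mathfrak a$ modulo $\cO^\times_+$. Then $v\mathfrak a^{-1}$ runs through the integral ideals. The smoothing at $\fl$ cancels the denominator in $\vartheta'$, and the pairing is $\pm2^{-g}\cL_{Q'}$.

The cocycle $[\chi_q1_{\cO_q^\times}]$ is $a\mapsto(1-a)(\chi_q1_{\cO_q})$. It is cohomologous to $a\mapsto(1-a)((\chi_q-1)1_{\cO_q})$, which has values in $I$ and equals $c_{\chi_q-1}$ modulo $I^2$. Now $I^{|Q'|+1}=0$, and $\chi_q-1\equiv t_q\lambda_q+s_q\ord_q$ modulo $I^2$ for some $s_q\in I$. So $\pm2^{-g}\cL_{Q'}$ is $\cE_{Q'}\prod_{q\in Q'}t_q$ plus a linear combination of the $\cE_{Q''}$ with $Q''\subsetneq Q'$. The result follows by induction on $Q'$.
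\end{proof}

\subsection{The boundary formula}
Let $V\in\cV_r$ and $k=g(r-1)$. For $v\in V_p^\times$, evaluation at $v$ gives an exact sequence
\[
0\to v^\perp\to\Hom(V_p,\cO\otimes\Z_p)\to\cO\otimes\Z_p\to0 .
\]
This is an extension of $\GL(V_p)$-equivariant bundles on $V_p^\times$. The $k$-th exterior power over $\Z_p$ of its extension class is a class
\[
u\in H^k_{\mathrm{cts}}(\GL(V_p),C(V_p^\times,\Z_p)\otimes\nu^{-1}).
\]
Put $\Omega=\mathbf e\cup u\in H^{g(2r-1)}_{\mathrm{cts}}(\GL(V_p),\Z_p)$.

\begin{theorem}\label{thm:boundary}
There are $\kappa_{Q'}\in\bA$, with $\kappa_Q=\kappa$, such that
\[
\langle\Omega\cup\gamma,\bar\xi_*Z_r\rangle\doteq\sum_{Q'\subset Q}\kappa_{Q'}\cE_{Q'} .
\]
\end{theorem}

\begin{proof}
Let $\cV_{1,r-1}$ be the groupoid of pairs $W\subset V$ with $W$ a summand of rank one. Put $V'=V/W$ and $U=\Hom(V',W)$.

We first move the pairing to $\cV_{1,r-1}$. Consider the subcomplex $\mathsf K=[\bigoplus_W\cM^W\to\cM]$ of $\sT\otimes\cM$. By Lemma \ref{lem:vanish}, the image of $\vartheta_r$ under $\mathsf L\to\cM$ comes from a unique class in $H_{D_r}(\cV_r,\cP\otimes\mathsf K)$. The total mass $\mathsf K\to A$ sends this class to $Z_r$. The projection to the first term of $\mathsf K$ sends it to a class
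\[
\mathsf b\in H_{D_r-1}(\cV_{1,r-1},\cP\otimes\cM^W).
\]
Since $\mathsf K$ maps to $[\cM^0\to\cM]$, the connecting morphism $A\to\cM^0[1]$ sends $Z_r$ to the image of $\pm\mathsf b$. By Lemma \ref{lem:eis} (i), the left-hand side of the theorem is therefore
\begin{equation}\label{eq:step1}
\pm\langle\Eis_V\circ(\mathrm{id}\otimes\xi\otimes u)\cup\gamma,\ \mathsf b\rangle .
\end{equation}

Next we pass to the Levi quotient. For $v\in W_p^\times$, the extension defining $u$ is the dual of $0\to W_p\to V_p\to V'_p\to0$, with $W_p$ trivialised by $v$. So the restriction of $u$ to $W_p^\times$ is $u_0\otimes\Nm^{-r}$, where $u_0\in H^k(\cV_{1,r-1},\nu(U))$ restricts to $\pm k!$ times the canonical class of $U$. The class $\gamma$ is inflated from $\cV_1\times\cV_{r-1}$, because $(\pi,1)$ has no eigenvalue $1$ on $H^i(U,A)$ for $i>0$. By Lemma \ref{lem:eis} (ii), the pairing \eqref{eq:step1} equals
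\begin{equation}\label{eq:step2}
\pm\langle e(V')\cup\Eis_W\circ(\mathrm{id}\otimes(\mathrm{res}\circ\xi_U)\otimes\Nm^{-r})\cup\gamma,\ \bar{\mathsf b}\rangle .
\end{equation}
Here $\bar{\mathsf b}$ is the image of $u_0\cap\mathsf b$ in
\[
H_{g-1+D_{r-1}}\bigl(\cV_1\times\cV_{r-1},\ \cP_U\otimes\cM^0(W)\otimes\nu(W)^{r-1}\otimes\ori(V')\bigr).
\]

We claim that $\bar{\mathsf b}\doteq\vartheta'\times Z_{r-1}$. Replacing $\cM^0(W)$ by $\cM(W)$ does not change this homology group, since $(\pi,1)$ acts on the quotient coefficients by $\ell^{r-1}$. Nor does tensoring with $\sT(V')$. This follows from the proof of Lemma \ref{lem:vanish}, applied to flags in $V'$, which gives vanishing above degree $D_{r-1}+2r-1$.

After these changes, $\bar{\mathsf b}$ comes from the component of $\vartheta_r$ along the quotient $\sT\to\bigoplus_W\sT(V')[1]$. The $\cP^0$-part of this component is the fundamental class of the corresponding Borel--Serre faces of $Y_r$. These form a bundle of $k$-dimensional tori over $Y_1\times Y_{r-1}$, and $u_0$ has degree $\pm k!$ on the fibres. With coefficients in $\mathsf L_U$, classes of top degree are determined by their $\cP^0$-parts. Hence $\bar{\mathsf b}$ is the image of $\pm k!\,\vartheta_1\times\vartheta_{r-1}$ under $\Lambda\mapsto h_\Lambda\otimes h_\Lambda^{r-1}$ on the first factor. Since $\pi$ acts trivially on the homology of $\cV_1$, the map $\Lambda\mapsto h_{\pi\Lambda}\otimes h_\Lambda^{r-1}$ gives $\ell^{1-r}$ times the same class. This proves the claim.

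Now insert the formula of Lemma \ref{lem:xi} into \eqref{eq:step2}. The term indexed by $Q'$ is $\cE_{Q'}\kappa_{Q'}$, where
\[
\kappa_{Q'}=\bigl\langle e\cup\gamma,\ (\textstyle\bigotimes_{q\in Q'}\xi_0\otimes\bigotimes_{q\notin Q'}\xi')_*Z_{r-1}\bigr\rangle .
\]
All morphisms at $Q$ have degree zero, and all classes were normalised by their $\cP^0$-parts. So no sign depends on $Q$.
\end{proof}

\section{Chern classes}\label{sec:chern}

The tautological bundle on $\Spec(R[1/p])\times B\cV_r$ has a top Chern class
\[
c_r\in H^{2r}(\cV_r,R\Gamma(R[1/p],A(r))).
\]
Since $A$ is self-injective, a linear form $y$ on $H_Q$ is the same as a morphism $R\Gamma(R[1/p],A(r))\to A[-1]$. So it gives a class $w(y)\in H^{2r-1}(\cV_r,A)$. We extend $w$ to the exterior algebra on the dual of $H_Q$.

Over $\cO[1/\fl]$ the class $w(y)$ depends only on $y|_H$. It is rationally primitive by the Whitney formula, because $H^0(F,\Q_p(i))=0$ for $i>0$. Hence
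\begin{equation}\label{eq:wz}
\langle w(y_1\wedge\dots\wedge y_g)\cup\gamma,\xi_{0*}Z_r\rangle\doteq(y_1\wedge\dots\wedge y_g)(z).
\end{equation}

\subsection{The auxiliary primes}
\'Etale maps induce local homeomorphisms on points over finite extensions of $F_q$. So an \'etale sheaf on an $F_q$-variety restricts to a $G_{F_q}$-equivariant sheaf on its $q$-adic space of points. Applied to $B_\bullet\GL_r$, this shows that $w(f_q)$ and $w(\partial_q)$ come from the continuous cohomology of $\GL_r(F_q)$.

\begin{lemma}\label{lem:exchange}
In $\Ext^{2r-1}(\cP(F_q^r),A)$ we have $w(\partial_q)\circ\bar\xi=w(f_q)\circ\xi_0$.
\end{lemma}

\begin{proof}
Let $\mathbb T$ be the diagonal torus. Let $\ord_a$ and $\lambda_a$ be $\ord_q$ and $\lambda_q$ of the $a$-th entry. On $\mathbb T$ the class $c_r$ is a product of first Chern classes. The $a$-th factor has a component $\beta_a\in H^2(\mathbb T,A)$, and its component in $H^1(\mathbb T)\otimes H^1(F_q)$ is the Kummer map. The Hilbert pairing is alternating. So for some unit $c$, the composites of the Kummer map with $\partial_q$ and $f_q$ are $c\ord_q$ and $-c\lambda_q$. Thus
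\[
w(\partial_q)|_{\mathbb T}=c\sum_a\ord_a\prod_{b\ne a}\beta_b,\qquad
w(f_q)|_{\mathbb T}=-c\sum_a\lambda_a\prod_{b\ne a}\beta_b .
\]
By transfer, the kernel of restriction from $\GL_r(\cO_q)$ to $\mathbb T(\cO_q)$ is killed by $r!$, so it vanishes in our sense. Hence $w(\partial_q)$ vanishes on $\GL_r(\cO_q)$, and both sides of the lemma have symbol zero. Their difference is $[x]$ for some $x\in H^{2r-1}(\GL_r(\cO_q),A)$.

Take coinvariants under the unipotent radical of the Borel subgroup, and pull back to $\cP(F_q)^{\otimes r}\simeq A[-r]$. Up to a common sign, $\xi_0$ becomes $o=\ord_1\cdots\ord_r$. Comparing symbols, $\bar\xi$ becomes
\[
o'=\sum_a\ord_1\cdots\lambda_a\cdots\ord_r
\]
plus a multiple of $o$. We have $\ord_a\cup\,o=0$ and $\ord_a\cup\,o'=-\lambda_a\cup o$. So the two sides have the same image. The image of $[x]$ is $\pm x|_{\mathbb T(\cO_q)}\cup o$. Hence $x|_{\mathbb T(\cO_q)}=0$, and so $x=0$.
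\end{proof}

\subsection{The primes above $p$}
We use Lazard's theory \cite{La} in the following form (see \cite[\S5]{RR}). For a locally analytic Banach representation of a compact $p$-adic Lie group, continuous and locally analytic cohomology agree. Differentiation of cocycles maps them, compatibly with products, to Lie algebra cohomology. For trivial coefficients this map is injective. Let $\mathsf x$ be a primitive generator of $H^{2r-1}(\mathfrak{gl}_r,\Q)$. It generates the kernel of restriction to $\mathfrak{gl}_{r-1}$.

Huber and Kings \cite{HK} prove the next lemma in the cohomology of the discrete group with coefficients in $K$. We need a version with bounded denominators.

\begin{lemma}\label{lem:HK}
There is a constant $c\in\Q_p^\times$, depending only on $p$ and $r$, with the following property. For every finite extension $K/\Q_p$, the Bloch--Kato logarithm of $c_r$ is the image of the continuous class $c\,\mathsf x$ in $\Q\otimes H^{2r-1}(\GL_r(\cO_K)^{\mathrm{discrete}},\cO_K)$.
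\end{lemma}

\begin{proof}
The integral syntomic complex of Fontaine and Messing lies in a functorial triangle
\[
R\Gamma_{\mathrm{cr}}(\mathcal X,\cO/J^{[r]})[-1]\to R\Gamma_{\mathrm{syn}}(\mathcal X,r)\to R\Gamma_{\mathrm{cr}}(\mathcal X,\cO)^{\varphi=p^r}.
\]
The last term depends only on $\mathcal X\otimes\mathbb F_p$. We use two standard facts.

First, there is a universal class in $H^{2r}_{\mathrm{syn}}(B_\bullet\GL_r,r)$, vanishing on $B_\bullet\GL_{r-1}$, which the period map sends to a power of $p$ times $c_r$ \cite{Nz}. Second, let $\mathcal X=\Spec(\cO_K)$. Then the first term is a perfect complex of $\Z_p$-modules, and $\cO/J^{[r]}\to\cO_{\mathcal X}$ identifies it rationally with $K[-1]$. Its map to $R\Gamma(K,\Q_p(r))$ is a fixed multiple of the Bloch--Kato exponential, since both are defined by the fundamental exact sequence (see \cite{NN}).

Let $\mathbb G$ be the smooth group scheme $1+pM_r$ over $\Z_p$. Modulo $p$, the map $B_\bullet\mathbb G\to B_\bullet\GL_r$ factors through the base point. So the pullback of the universal class lifts canonically to the first term of the triangle. Its image in $H^{2r-1}(B_\bullet\widehat{\mathbb G},\cO)$ is represented by an analytic cocycle with coefficients in $\Z_p$. This class vanishes on $1+pM_{r-1}$, so its derivative is $c\,\mathsf x$ for some $c\in\Q_p$.

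Pull back to $\Spec(\cO_K)\times B\mathbb G(\cO_K)$. Two maps of perfect $\Z_p$-complexes that agree rationally agree up to bounded torsion. So by the two facts, after rescaling $c$, we obtain the assertion on $\mathbb G(\cO_K)$. It follows for $\GL_r(\cO_K)$ by transfer.

If $c$ were zero, then $w(y\circ\mu_p)$ would vanish for all $y$ and all $F$. By \eqref{eq:wz} and Proposition \ref{prop:volume} we would always have $\mu_p=0$. By \eqref{eq:Lp} this is false for high layers of $\Q_\infty$.
\end{proof}

Let $y_1,\dots,y_g$ be the coordinates of $\mu_p:H_Q\to F\otimes\bA$ in the basis $(b_i)$. Put $\eta=\prod_{v\mid p}(1-\Nm v^{-r})$.

\begin{prop}\label{prop:local}
On $\cV_r$ we have $\Omega=c'\eta\,d_F^{\,1-r}\,w(y_1\wedge\dots\wedge y_g)$, with a universal constant $c'$.
\end{prop}

\begin{proof}
Choose a basis of $V_p$, with first vector $v_0$, and restrict to the principal congruence subgroup of level $p^2$. Its orbits on $V_p^\times$ are $\eta p^{2gr}$ cosets of $p^2V_p$. They are permuted transitively by $\GL(V_p)$, which acts trivially on Lie algebra cohomology. So $\Omega$ is $\eta p^{2gr}$ times the contribution of $v_0+p^2V_p$.

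Let $\nabla_i$ be the partial derivatives on $V_p$. Send the Dirac measure at $v_0+a$ to $\exp(a\cdot\nabla)$. This maps measures on our coset to the Tate algebra $\mathcal D=\Q_p\langle p\nabla_1,\dots,p\nabla_{gr}\rangle$, which pairs with the analytic functions on $v_0+pV_p$. The restriction of $u$ has a cocycle with values in these functions, because the first coordinate splits the extension defining $u$ analytically. So we may compute in Lie algebra cohomology.

By the Koszul complex, a class of the affine Lie algebra of degree $gr$ with values in $\mathcal D\otimes\nu$ is determined by its total mass on the translations. The same holds with $\Q_p[\nabla]$ in place of $\mathcal D$. All $p^{2gr}$ cosets of $p^2V_p$ contribute equally to the mass of $\mathbf e$. So the part of $\mathbf e$ on our coset is $p^{-2gr}\mathbf e^{\mathrm{alg}}$, where $\mathbf e^{\mathrm{alg}}$ is the class of mass one with values in $\Q_p[\nabla]\otimes\nu$. Thus
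\[
\Omega=\eta\,\mathbf e^{\mathrm{alg}}\cup u^{\mathrm{alg}},
\]
where $u^{\mathrm{alg}}$ is defined like $u$, using formal power series at $v_0$.

These two classes commute with extension of scalars. Over $\C_p$ they are, up to universal constants, external products over the embeddings $\sigma$ of the corresponding classes for $\mathfrak{gl}_r$. Let $\mathsf x'\in H^{2r-1}(\mathfrak{gl}_r,\Q)$ be the cup product for one factor. The stabiliser of $v_0$ has the same cohomology as $\mathfrak{gl}_{r-1}$, so $\mathsf x$ vanishes on it. By Shapiro's lemma $u^{\mathrm{alg}}\cup\mathsf x=0$. Hence $\mathsf x'\cup\mathsf x=0$, and $\mathsf x'$ is a scalar multiple of $\mathsf x$.

In the product decomposition, $\det V_p\otimes\det v^\perp=\det(F\otimes\C_p)^{2r-1}$ is trivialised by the idempotents instead of the $b_i$. So $\Omega$ is a universal multiple of $\eta\,d_F^{-(2r-1)/2}\prod_\sigma\sigma^*\mathsf x$. Finally, Lemma \ref{lem:HK} gives $\prod_\sigma\sigma^*\mathsf x\doteq\sqrt{d_F}\,w(y_1\wedge\dots\wedge y_g)$.
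\end{proof}

\section{The equivariant Tamagawa number conjecture}

\subsection{Leading terms}

\begin{prop}\label{prop:leading}
We have $\cL_{Q'}=0$ for $Q'\subsetneq Q$, and $\cL_Q=\Det(\psi)\prod_qt_q$.
\end{prop}

\begin{proof}
For a Galois module $N$, let $C(N)$ be the mapping fibre of
\[
R\Gamma(\cO[1/p\fl Q'],N)\to\bigoplus_{v\in S\cup Q'}R\Gamma(F_v,N).
\]
Let $F'/F$ be cut out by the $\lambda_q$ with $q\in Q'$, and take $N=\Z_p\llbracket\Gal(F'_\infty/F)\rrbracket(r)$. There is no local condition at $\fl$, so by duality $C(\mathbb F_p(r))$ is concentrated in degrees $1$ and $2$. Hence $C(N)$ is square, of rank bounded independently of $m$.

The abelian case of the EIMC (Theorem \ref{thm:MC}) gives a trivialisation of $C(N)$ that sends the differential to the Deligne--Ribet element smoothed at $\fl$. Specialise at $\chi$ and divide by the smoothing factor $1-\ell^{1-r}$. We obtain a trivialisation of $C=C(B(\chi)(r))$ that sends the differential to $\cL_{Q'}$.

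By excision, $C_0=C\otimes^{\mathbb L}B/I$ is the mapping fibre of the map from \eqref{eq:model} to $\bigoplus_{q\in Q'}R\Gamma(\cO/q,A(r))$. So it is represented by
\[
\begin{pmatrix}\mu_p&0\\ (f_q)&0\end{pmatrix}:\ (H\otimes\bA)\oplus\bA^{Q'}\longrightarrow(P\otimes\bA)\oplus\bigoplus_{q\in Q'}\bA\ord_q .
\]
Its trivialisation is the product of $\Det$ and the local trivialisations that give the Euler factors. Indeed, this can be checked over $F_\infty$, where a trivialisation is determined by its non-zero value on the differential.

The Bockstein map $H^0(F_q,A)\to H^1(F_q,A)\otimes I/I^2$ is $\pm(\chi_q-1)$, with a sign independent of $\chi_q$. Choose the sign of the basis of $\bA^{Q'}$ so that the $q$-th basis vector goes to $\chi_q-1$. An unramified deformation $1+s\ord_q$ has Euler factor $s$ to first order. So in these bases the local trivialisations are the standard ones.

Lift the above model to a model of $C$. Its last $|Q'|$ columns have entries in $I$, and $I^{|Q'|+1}=0$. So the determinant depends only on the first $g$ columns modulo $I$, and on the classes of the other columns in $H^2(C_0)\otimes I/I^2$. By naturality of the Bockstein map, these classes are the images of the $t_q\lambda_q+s_q\ord_q$. The localisations of the global class $x_q$ sum to zero in $H^2(C_0)$. So $\lambda_q$ equals $-\mu_p(x_q)$ there, modulo unramified classes. Hence
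\[
\cL_{Q'}=\Det\begin{pmatrix}\mu_p&(-t_q\mu_p(x_q))\\ (f_q)&*\end{pmatrix}.
\]
Recall that $\mu_p$ has rank $g-\delta$. If $|Q'|<\delta$, the determinant is therefore zero. If $Q'=Q$, it does not depend on the block $*$. We may then take out $\prod_qt_q$ and replace $*$ by the identity. What remains is $\Det(\psi)$, by \eqref{eq:psi}.
\end{proof}

\subsection{Permutation characters}

\begin{theorem}\label{thm:trivial}
Let $F$ be any totally real field, $p$ an odd prime and $r>1$ odd. Then $\Det(\mu_\infty)=\zeta_{F,S}(r)$. Consequently the refined formula holds for all virtual permutation characters.
\end{theorem}

\begin{proof}
Write $\varepsilon(F)$ for the value of $\varepsilon$ at the trivial character of $F$. First let $g\ge3r$. Propositions \ref{prop:leading} and \ref{prop:rankone} and Theorem \ref{thm:boundary} give
\begin{equation}\label{eq:first}
\langle\Omega\cup\gamma,\bar\xi_*Z_r\rangle\doteq\kappa\Det(\psi).
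\end{equation}

After a change of coordinates of determinant one, we may assume that $y_1,\dots,y_\delta$ vanish on $H$. Then $y_i=\sum_qy_i(x_q)\partial_q$ for $i\le\delta$, and so
\[
y_1\wedge\dots\wedge y_g=\det(y_i(x_q))_{i\le\delta,\,q\in Q}\cdot\bigwedge_q\partial_q\wedge y_{\delta+1}\wedge\dots\wedge y_g .
\]
Apply $w$, multiply by $\gamma$ and pair with $\bar\xi_*Z_r$. By Lemma \ref{lem:exchange} we may replace every $\partial_q$ by $f_q$, provided that we replace $\bar\xi$ by $\xi_0$. On $H\otimes\bA$, the resulting $g$-form is the exterior product of the coordinates of $\psi$. So by \eqref{eq:wz} and Proposition \ref{prop:local},
\[
\langle\Omega\cup\gamma,\bar\xi_*Z_r\rangle\doteq c'\eta\,d_F^{\,1-r}\,{\det}_z(\psi).
\]

Compare this with \eqref{eq:first}. Since $\kappa\ne0$ and $\psi$ is invertible, we have $c'\neq0$. The functions $\Det$ and $\det_z$ are proportional, with a ratio in $\Q_p$, and we have just computed that ratio. Evaluating both at $\mu_\infty$ and using Proposition \ref{prop:volume}, we find
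\[
\kappa\Det(\mu_\infty)\doteq\eta\,d_F^{\,1-r}\,{\det}_z(\mu_\infty)\doteq\kappa\,\eta\,\zeta_F(r)=\kappa\,\zeta_{F,S}(r).
\]
So $\varepsilon(F)$ is universal. There is a real abelian field of degree $g$, and thus $\varepsilon(F)=1$ by Lemma \ref{lem:abelian}.

Now let $F$ be arbitrary. For a prime $a\ge3r$, choose a totally real Galois extension $F'/F$ with group $(\Z/a)^2$. Let $F_0,\dots,F_a$ be its intermediate fields of degree $a$. The Brauer relation for $(\Z/a)^2$ gives $\varepsilon(F)^a\varepsilon(F')=\prod_i\varepsilon(F_i)$. So $\varepsilon(F)^a=1$ by the first case. Two different choices of $a$ give $\varepsilon(F)=1$.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{thm:main}
Let $E/K$ be a Galois extension of totally real number fields with group $G$. Let $p$ be an odd prime and let $r>1$ be odd. Let $\Xi$ be a set of characters which, together with the permutation characters and the absolutely abelian characters, generates the group of virtual $\C_p$-valued characters of $G$. For each $\chi\in\Xi$, assume the $\chi$-part of Schneider's conjecture and the $p$-adic Beilinson conjecture for $\chi\omega^{1-r}$.

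Then $T\Omega(E/K,r)$ is rational and its $p$-part is torsion. If moreover the EIMC holds for $E/K$, then the $p$-part of the ETNC for $(h^0(\Spec(E))(r),\Z[G])$ holds.
\end{theorem}

\begin{proof}
The refined formula holds for each generator, by \eqref{eq:Lp}, Theorem \ref{thm:trivial} and Lemma \ref{lem:abelian}. So it holds for all characters, and Proposition \ref{prop:descent} applies.
\end{proof}

\begin{remark}
If $\Xi$ is the set of all irreducible characters, we recover \cite[Theorem 4.19]{Ni} for odd $r$.
\end{remark}

\begin{corollary}\label{cor:uncond}
Suppose that every character of $G$ is a $\Z$-linear combination of permutation characters and absolutely abelian characters. Then for every odd $r>1$ the element $T\Omega(E/K,r)$ is rational, and its $p$-part is torsion for every odd $p$. This $p$-part vanishes if $G$ has abelian Sylow $p$-subgroups, or if the $\mu$-invariant of $E(\zeta_p)$ is zero.
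\end{corollary}

\begin{proof}
Take $\Xi$ to be empty and use Theorem \ref{thm:MC}.
\end{proof}

\begin{example}
Let $G\simeq S_n$, with $K$ any totally real field. The characters induced from the trivial characters of the Young subgroups span the character group. The Sylow $p$-subgroups are abelian if $n<p^2$. So for every odd $r>1$, the $p$-part of the ETNC holds at all odd $p>\sqrt n$. For $n\le8$ this is the ETNC for $(h^0(\Spec(E))(r),\Z[\frac12][G])$.
\end{example}

\begin{example}
Let $K=\Q$ and $G\simeq\Aff(q)=\mathbb F_q\rtimes\mathbb F_q^\times$, where $q>2$ is a prime power. The linear characters of $G$ are absolutely abelian. The only other irreducible character is $\ind_{\mathbb F_q^\times}^G1-1$. All Sylow subgroups of $G$ are abelian. So the ETNC for $(h^0(\Spec(E))(r),\Z[\frac12][G])$ holds for every odd $r>1$. In \cite[Example 4.24]{Ni} this was conditional on both Schneider's conjecture and the $p$-adic Beilinson conjecture.
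\end{example}

\end{document}
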